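\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\ssupp}{\mathit{ss}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\nd}{\mathrm{nd}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
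\newcommand{\fu}{\mathfrak u}

\title{Cusp forms peak at the Kostant point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a split simple adjoint group with exponents $m_i$, and $X$ a curve of genus $g\ge 2$ over $\Fq$, in characteristic large compared with $G$. We determine the sup-norm of the everywhere unramified cusp form attached to a geometrically irreducible parameter with minimal centralizer. It is $q^{(g-1)\sum m_i^2/2}$ times the $L^2$-norm, up to a factor $C^gq^{O(1)}$ with constants depending only on $G$. This size is attained at the bundle over which the Kostant section meets the global nilpotent cone. The proof uses the hyperbolic symmetry by which Nadler and Taylor identified the Whittaker functional with a microstalk. We also show that in positive characteristic the characteristic cycle of the Hecke eigensheaf is the global nilpotent cone.
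\end{abstract}

\tableofcontents

\section{Introduction}

Fix a smooth, projective, geometrically connected curve $X$ of genus $g\geq 2$ over $\Fq$, and a split simple adjoint group $G$ with dual group $G^\vee$. Write $r$ for its rank, $\Phi^+$ for its positive roots, $m_1,\dots,m_r$ for its exponents and $h$ for its Coxeter number. We assume that the characteristic satisfies $p>2h-2$, and fix $\ell\neq p$ and an isomorphism $\Ql\simeq\mathbb C$. The letter $C$ stands for constants depending only on $G$.

\subsection{Main result}
The sup-norm problem asks how large a cusp form can be, compared with its $L^2$-norm, as the space on which it lives grows. Here the space is $\Bun_G(\Fq)$. Its volume is about $q^n$, where $n=(g-1)\dim G$, and we put
\[
\|f\|_2^2=q^{-n}\sum_{E\in\Bun_G(\Fq)}\frac{|f(E)|^2}{|\Aut E|}.
\]
The trivial bound is $|f(E)|\le (q^n|\Aut E|)^{1/2}\|f\|_2$.

Let $\sigma:\pi_1(X)\to G^\vee(\Ql)$ be a continuous homomorphism whose restriction to the geometric fundamental group is irreducible, with centralizer the center of $G^\vee$. Geometric Langlands attaches to $\sigma$ a cuspidal Hecke eigenform $f_\sigma$, well defined up to a scalar (see \ref{eigen}). For $G=\mathrm{PGL}_{r+1}$ these are all the everywhere unramified cuspidal eigenforms with geometrically irreducible parameter, by \cite{La} and strong multiplicity one.

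Set $\kappa=\sum m_i^2$. Our main result, Theorem \ref{main}, is the two-sided estimate
\begin{equation}\label{intro}
C^{-g}\,q^{(g-1)\kappa/2+r}\ \le\ \frac{\|f_\sigma\|_\infty}{\|f_\sigma\|_2}\ \le\ C^{g}\,q^{(g-1)\kappa/2+|\Phi^+|}.
\end{equation}
So the sup-norm is the volume raised to the power
\[
\frac{\kappa}{2\dim G}+O\Big(\frac1g+\frac1{\log q}\Big).
\]
The lower bound is attained at the bundle $E_0=\rho^\vee(\omega)$, which we call the Kostant point. The trivial bound at $E_0$ exceeds this by the square root of the volume.

Away from the cusp the form is much smaller. On semistable bundles we get the bound $C^gq^{(g+1)|\Phi^+|/2}$, whose limiting volume exponent $|\Phi^+|/(2\dim G)$ is less than $1/4$ for every $G$. On very stable bundles we get $C^g$.

Over number fields the problem goes back to Iwaniec and Sarnak \cite{IS}. In higher rank and in the eigenvalue aspect, Blomer and Maga \cite{BM} improved the trivial bound on compact sets. Brumley and Templier \cite{BT} found large values in the cusp coming from the Whittaker function, and Blomer, Harcos and Maga \cite{BHM} proved global upper bounds, which do not match those lower bounds. The closest work to ours is by Sawin \cite{Saw}, on newforms of squarefree level for $\mathrm{GL}_2$ over function fields. He introduced the method of bounding a cusp form by the characteristic cycle of its eigensheaf. We know of no earlier determination of the exponent in rank greater than one.

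Our starting point is the theorem of Nadler and Taylor \cite{NT} that the Whittaker functional is a shifted microstalk. They prove it by using the hyperbolic symmetry of $\Bun_G$ at $E_0$ to make restriction to an attracting locus microlocal. We use the same symmetry at every unstable bundle. The stalk of the eigensheaf at $E$ is the cohomology of a perverse sheaf on the variety $\Lambda_E$ of nilpotent Higgs fields. This suggests a bound $q^{\dim\Lambda_E/2}$, which is too weak in the cusp. Hyperbolic symmetry shows that the Higgs fields preserving a step of the Harder--Narasimhan filtration contribute through a constant term, so they can be discarded. What remains has dimension at most $(g-1)\kappa+2|\Phi^+|$. At $E_0$ it is a single orbit, and we recover an $\ell$-adic form of the microstalk of \cite{NT}.

To control Betti numbers we prove, in Theorem \ref{cc}, that the characteristic cycle of the eigensheaf is the global nilpotent cone with its multiplicities. This description goes back to Laumon \cite{Lau}, and in characteristic zero it is a theorem of Gaitsgory and Raskin \cite{GLC}. In positive characteristic, \cite{GR} constructs the eigensheaf as a sheaf of nearby cycles and \cite{OAI} proves that it is nonzero. Theorem \ref{cc} is a quantitative strengthening of that non-vanishing.

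\begin{remark}
Because of the factor $C^g$, for fixed $q$ the estimate \eqref{intro} determines the exponent only up to $O(1/\log q)$. We do not treat ramified forms, or parameters with larger centralizer.
\end{remark}

\subsection{Overview}
Sect.~\ref{attract} contains the general result, Theorem \ref{general}. For a perverse sheaf whose hyperbolic localizations vanish, it computes cohomology along an attracting locus from the nondegenerate covectors alone. Sect.~\ref{roots} proves an inequality for root systems.

In Sect.~\ref{eigen} we compute the characteristic cycle of the eigensheaf, and in Sect.~\ref{betti} we bound the Betti numbers of its stalks. In Sects.~\ref{hyp} and \ref{count} we bound the degrees of the stalks. Sect.~\ref{kost} computes the stalk at the Kostant point, and Sect.~\ref{sup} assembles the estimates.

\subsection{Acknowledgements}
Besides \cite{NT} and \cite{Saw}, we borrow the following ideas. Microlocalization by vanishing cycles comes from \cite{KS}, and Proposition \ref{micro}(2) is the dimensional reduction of \cite[Appendix A]{Da}. Specialization from characteristic zero is the method of \cite{GR}. The Hecke modification used in Proposition \ref{ula} is the one behind the singular support theorem of \cite{AGKRRV}, which builds on \cite{NY}. The computation of $\|f_\sigma\|_2$ is a geometric version of the Rankin--Selberg formula.

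\section{General results}

\subsection{Some $\ell$-adic microlocal theory}\label{prelim}
A sheaf will mean a constructible complex of $\Ql$-sheaves, and we write $\langle a\rangle=[a](a/2)$. The singular support $\ssupp(\cF)$ and characteristic cycle $\CC(\cF)$ are those of \cite{Be,Sai}, extended to $\Ql$-coefficients in \cite{UYZ,Ba}. We abbreviate ``universally locally acyclic'' to ULA.

For a function $u$, let $\phi_u$ be the unipotent vanishing cycles. We normalize it to be perverse exact and to be the identity on sheaves supported on $\{u=0\}$. It commutes with Verdier duality, smooth pullback and proper pushforward. On a smooth variety, $\phi_u\cF$ is supported where $du\in\ssupp(\cF)$.

If $\Gm$ acts on $Y$, we have the inclusion $i:Y^{\ge0}\to Y$ of the attracting locus and the limit map $\pi:Y^{\ge0}\to Y^0$ to the fixed locus. Hyperbolic localization is the functor $\pi_!i^*$. We use two facts.
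\begin{itemize}
\item[(R)] On equivariant sheaves, hyperbolic localization commutes with $\phi_u$ for any invariant function $u$ \cite{Ri}.
\item[(V)] Let $u$ be a function and $\cK$ a sheaf on $Z$. Pull $\cK$ back to $\{u=\tau\xi_0\}\subset Z\times\bA^2$. Then its vanishing cycles for $\tau$ are zero along $\xi_0=0$. This is Verdier's theorem that specialization to the normal cone does not change the restriction to the vertex \cite[SP5]{Ve}.
\end{itemize}

\subsection{Stalks along an attracting locus}\label{attract}
Let $A=\Gm^s$ act linearly on a vector space $V$ of dimension $d$. Let $Y$ be a smooth affine $A$-variety with an equivariant \'etale map $\eta:Y\to V$, and let $\cF$ be an equivariant perverse sheaf on $Y$. We use $d\eta$ to identify all cotangent spaces of $Y$ with $V^*$. Let $S$ be either a point or $\bA^s$ with the scaling action, and let $e:S\to Y$ be equivariant.

On $Y\times S\times V^*$ consider the invariant function
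\[
\ev(y,t,\xi)=\xi\big(\eta(y)-\eta(e(t))\big)
\]
and the perverse sheaf $\phi_{\ev}(\cF\boxtimes\Ql\langle\dim S+d\rangle)$. At a point of its support, the derivative of $\ev$ in $\xi$ vanishes, so $\eta(y)=\eta(e(t))$. Since $\eta$ is \'etale, the locus $y=e(t)$ is open and closed in this set. Let $\mu$ be the corresponding direct summand, regarded as a perverse sheaf on $S\times V^*$.

\begin{prop}\label{micro}
\begin{enumerate}
\item If $(t,\xi)$ is in the support of $\mu$, then $\xi\in\ssupp(\cF)_{e(t)}$.
\item The $!$-pushforward of $\mu$ to $S$ is $e^*\cF\langle\dim S-d\rangle$.
\item Suppose $S$ is a point, with image $y_0$. Suppose $Y$ is open in a separated scheme on which an affine group $H$ acts fixing $y_0$, and $\cF$ is restricted from an $H$-equivariant sheaf. Then the pullback of $\mu$ along any orbit map $H\to V^*$ is constant.
\end{enumerate}
\end{prop}

\begin{proof}
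(1) The derivative of $\ev$ in $y$ is $\xi$.

(2) Put $Z=Y\times S$ and $v=\eta(y)-\eta(e(t))$, and let $\cK$ be the sheaf $\cF\boxtimes\Ql\langle\dim S+d\rangle$ on $Z$. Consider
\[
\overline Z=\{\xi(v)=\tau\xi_0\}\subset Z\times\bP(V^*\oplus\bA^1)\times\bA^1_\tau .
\]
Where $\xi_0\ne0$ this is the graph of $\ev$. Along $\xi_0=0$, the pullback of $\cK$ has no vanishing cycles for $\tau$, by (V) applied in the charts $\xi_j=1$. So the $!$-pushforward of $\phi_{\ev}$ to $Z$ is $\phi_\tau$ of the pushforward along the proper map $\overline Z\to Z\times\bA^1$.

The fibers of this map are hyperplanes, except over $\{v=0,\tau=0\}$, where they are all of $\bP^d$. So the pushforward is built from shifts of the pullback of $\cK$, which have no vanishing cycles, and from $\cK|_{v=0}\langle-2d\rangle$ placed at $\tau=0$. Now restrict to the graph of $e$.

(3) The sheaf $\mu$ depends only on a neighborhood of $y_0$, so we may assume $\eta^{-1}(0)=\{y_0\}$. On the affine open set $\{(a,y):ay\in Y\}$ of $H\times Y$, the ideal of $H\times\{y_0\}$ is generated by the coordinates of $\eta(y)$. Hence $\eta(ay)=M(a,y)\eta(y)$ for a matrix of functions $M$, and $M(a,y_0)$ is the derivative of $a$ at $y_0$.

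Near $H\times\{y_0\}\times V^*$, the substitution $\xi\mapsto\xi\circ M(a,y)$ is invertible and takes $\ev(y,\xi)$ to $\ev(ay,\xi)$. By equivariance of $\cF$ and smooth base change, the pullbacks of $\mu$ along the projection and along the action $H\times V^*\to V^*$ are isomorphic.
\end{proof}

For $1\le i\le s$, let $L_i\subset V^*$ be the sum of the weight spaces that are nonnegative for the $i$th factor of $A$. This is the annihilator of the positive part of $V$. Put $L=\bigcup_i L_i$.

\begin{theorem}\label{general}
Assume that the coordinates of each weight of $V$ are all $\ge0$ or all $\le0$. Assume that the hyperbolic localization of $\cF$ vanishes for each of the $s$ factors of $A$. Then
\[
R\Gamma_c(S,e^*\cF)\langle\dim S-d\rangle\simeq R\Gamma_c\big(S\times(V^*\setminus L),\mu\big).
\]
In particular the left side lies in degrees at most $\dim\{(t,\xi):\xi\in\ssupp(\cF)_{e(t)}\setminus L\}$.
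\end{theorem}

\begin{proof}
By Proposition \ref{micro}(2), we must show that $R\Gamma_c(S\times L,\mu)=0$. By Mayer--Vietoris it suffices to treat each intersection $L_I=\bigcap_{i\in I}L_i$ with $I$ nonempty.

Choose $i\in I$ and consider the $i$th factor of $A$. By the K\"unneth formula, the hyperbolic localization of $\cF\boxtimes\Ql$ on $Y\times S\times V^*$ vanishes. By (R), so does that of its vanishing cycles, and so does that of the summand $\mu$. The attracting locus in $S\times V^*$ is $S\times L_i$. Thus $\mu$ has zero $!$-pushforward along the limit map $S\times L_i\to S^0\times(V^*)^0$.

A weight of $V^*$ that is positive for the $i$th factor is nonnegative for every factor. So $L_I$ contains the positive part of $V^*$, and $S\times L_I$ is a union of fibers of the limit map. Its compactly supported cohomology therefore vanishes.

The last assertion holds because a perverse sheaf has no compactly supported cohomology above the dimension of its support.
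\end{proof}

\subsection{An inequality for root systems}\label{roots}
Let $\Phi$ be a reduced root system with simple roots $\alpha_i$, fundamental coweights $\varpi_i^\vee$ and Weyl group $W$. Let $\rho^\vee=\sum\varpi_i^\vee$, so that $\alpha(\rho^\vee)=\hgt\alpha$. Write $\dist(x)$ for the distance from a real number $x$ to $[0,1]$.

\begin{prop}\label{ineq}
Let $y$ be a real coweight such that, for every $i$,
\begin{enumerate}
\item[(a)] $\alpha_i(y)\le1$, and
\item[(b)] some positive root $\alpha$ involving $\alpha_i$ has $\alpha(y)\ge0$.
\end{enumerate}
Then $y$ is in the convex hull of $W\rho^\vee$, and
\[
\sum_{\alpha>0}\dist(\alpha(y))\le\sum_{\alpha>0}(\hgt\alpha-1).
\]
\end{prop}

\begin{proof}
We induct on the rank, the case of rank zero being empty. Choose a maximal proper subset $J$ of the simple roots such that (b) holds in the subsystem $\Phi_J$. The empty set is a candidate. The level of a positive root is the sum of its coefficients outside $J$. Every root of positive level is a sum of roots of level one.

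Suppose at least two simple roots lie outside $J$. For each $i\notin J$, condition (b) fails in $\Phi_{J\cup\{i\}}$, and it can only fail at $i$. So all roots of level one are negative on $y$. Then all roots of positive level are negative on $y$, which contradicts (b). Hence the complement of $J$ is a single index $i$. By (b) again, some root $\beta$ of level one has $\beta(y)\ge0$.

Write $y=y_J+c\varpi_i^\vee$ and $\rho^\vee=\rho_J^\vee+c_0\varpi_i^\vee$, with $y_J$ and $\rho_J^\vee$ in the span of the coroots of $\Phi_J$. By induction, $y_J$ is in the convex hull of $W_J\rho_J^\vee$. We claim that
\begin{equation}\label{crange}
1-c_0\le c\le c_0 .
\end{equation}
The upper bound holds because $\rho^\vee-y$ is dominant. For the lower bound, a root $\alpha$ of level one has $\alpha(\rho_J^\vee)=\hgt\alpha-c_0\ge1-c_0$. The group $W_J$ preserves levels, and its longest element $w_J$ negates $\rho_J^\vee$. So $|\alpha|\le c_0-1$ on $W_J\rho_J^\vee$. Hence $c\ge-\beta(y_J)\ge1-c_0$.

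Both $\rho_J^\vee+c_0\varpi_i^\vee$ and $\rho_J^\vee-c_0\varpi_i^\vee=-w_J\rho^\vee$ lie in $W\rho^\vee$. So \eqref{crange} gives the first assertion.

The roots of level zero satisfy the desired inequality by induction. For $j\ge1$, put
\[
D_j(x)=\sum_{\alpha\text{ of level }j}\dist\big(\alpha(\rho_J^\vee)+x\big).
\]
This function is convex, and applying $w_J$ shows that $D_j(x)=D_j(1-x)$. By \eqref{crange}, $jc$ lies in $[1-jc_0,jc_0]$. Using convexity first in $y_J$ and then in $x$, we get
\[
\sum_{\alpha\text{ of level }j}\dist(\alpha(y))\le D_j(jc)\le D_j(jc_0)=\sum_{\alpha\text{ of level }j}(\hgt\alpha-1).\qedhere
\]
\end{proof}

\section{Application to automorphic sheaves}

We work over $k=\overline{\mathbb F}_q$ unless Frobenius is mentioned. Fix $T\subset B\subset G$, with unipotent radical $N\subset B$. Identify $\fg$ with $\fg^*$ by an invariant form $(\ ,\ )$. Our bound on $p$ implies $p\nmid|W|$, as well as the characteristic hypotheses of \cite{AGKRRV,GR}.

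A cotangent vector to $\Bun_G$ at $E$ is a Higgs field $\theta\in H^0(\fg_E\otimes\omega)$. Let $\Lambda$ be the scheme-theoretic zero fiber of the Hitchin map, and let $\Lambda_E$ be its fiber over $E$. The stack $\Lambda$ has dimension $n$ \cite[Appendix D]{AGKRRV}, and so does the Hitchin base. Hence on a smooth chart $Y\to\Bun_G$, the pullback of $\Lambda$ is a half-dimensional local complete intersection in $T^*Y$.

Let $P$, with unipotent radical $U$ and Levi quotient $M$, be the Harder--Narasimhan parabolic of a bundle $E$. Since $p>2h-2$, the graded pieces of $\fg_E$ under $M$ are semistable \cite{IMP}. So $\fu_E$ and $\fp_E$ are the parts of the Harder--Narasimhan filtration of $\fg_E$ of positive and of nonnegative slope.

\subsection{The eigensheaf and its characteristic cycle}\label{eigen}
Lift $X$ to a smooth projective curve over the Witt vectors of $k$. Let $K$ be an algebraic closure of their fraction field, and let $R\subset K$ be its valuation ring. The geometric local system $\sigma$ extends to $X_R$. The cone $\Lambda_R$ is flat over $R$, being a local complete intersection of the expected dimension in both fibers.

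In characteristic zero there is a constructible perverse Hecke eigensheaf $\cF_K$ on $\Bun_{G,K}$ with eigenvalue $\sigma$. It is simple on each connected component, and $\CC(\cF_K)=[\Lambda_K]$. This is proved in \cite{GLC} and \cite{FR}, using that $g\ge2$ and that $G$ has connected center. See \cite[Sect.~2]{GR} for the passage to $\ell$-adic sheaves.

By \cite[Theorem 1.7]{HS}, restriction to the generic fiber is an equivalence from ULA sheaves over $R$ to sheaves over $K$. Let $\cF_R$ be the ULA extension of $\cF_K$, and let $\cF$ be its special fiber. Hecke functors preserve ULA sheaves \cite{GR}, so $\cF_R$ and $\cF$ are eigensheaves. The sheaf $\cF$ is perverse, and $\ssupp(\cF)\subset\Lambda$ by \cite[Theorem 14.4.3]{AGKRRV}.

\begin{prop}\label{ula}
Let $Y\to\Bun_{G,R}$ be a smooth chart. Let $u:Y\to\bA^1_R$ be a function whose relative differential is nowhere in $\Lambda_R$. Then $\cF_R$ is ULA with respect to $u$.
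\end{prop}

\begin{proof}
By \cite[Theorem 1.6]{HS}, we may base change to a rank one valuation ring over $\bA^1_R$ with algebraically closed fraction field. Let $\Theta$ denote the full vanishing cycles over this ring, so that $\Theta(\cF_R)=0$. After subtracting a constant from $u$, we must show that $\Theta(\cF_R|_Z)_w=0$, where $Z=\{u=0\}$ and $w$ is a closed point of the special fiber.

If $du(w)$ is not pulled back from $\Bun_G$, then $Z\to\Bun_G$ is smooth at $w$ and there is nothing to prove. So let $du(w)=\theta$ be a Higgs field on $E_w$, and choose a point $x$ where $\theta(x)$ is not nilpotent.

Conjugate $\theta(x)$ into $\fb$ so that its semisimple part $\theta_s\neq 0$ lies in $\operatorname{Lie}T$. Choose a cocharacter $\lambda_0$ with $(\theta_s,d\lambda_0)\ne0$. Let $\lambda$ be the sum of its translates under the group generated by the reflections in the roots vanishing on $\theta_s$. Since $p\nmid|W|$, we have $(\theta(x),d\lambda)\ne0$. In the grading $\fg=\bigoplus\fg_j$ by $\lambda$, the element $\theta(x)$ lies in $\fg_0$ and acts invertibly on $\fg_j$ for $j\ne0$. By successive approximation we can trivialize $E_w$ on the formal disc at $x$ so that $\theta\in\fg_0[[t]]dt$.

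\emph{Step 1.} Let $Y_1$ classify triples $(y,x',E')$, where $E'$ is a modification of $E_y$ at $x'$ of type exactly $\lambda$. Let $Z_1\subset Y_1$ be the preimage of $Z$. Let $w_1\in Z_1$ be the modification of $E_w$ at $x$ by $t^\lambda$.

The map $Y_1\to\Bun_G$ recording $E'$ is smooth. Fix $E'$ and move the point $x'$ at which the modification is undone. This deforms $E_w$ by the cocycle $\pm d\lambda/t$, which pairs with $\theta$ to $\pm(\theta(x),d\lambda)\ne0$. So $Z_1\to\Bun_G$ is smooth at $w_1$.

Let $Y_2$ classify in addition a modification $E''$ of $E'$ at $x'$, of type at most the inverse of $\lambda$. The projection $\pi:Y_2\to Y_1$ is proper. Let $Z_2=\pi^{-1}(Z_1)$, and let $\cK$ be the pullback of $\cF_R$ by $E''$, tensored with the Satake kernel. By the eigenproperty, $\pi_*\cK$ is the pullback of $\cF_R$ by $E'$, tensored with a local system. Hence
\begin{equation}\label{step1}
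\Theta(\pi_*\cK|_{Z_1})_{w_1}=0 .
\end{equation}

\emph{Step 2.} The condition $E''=E_y$ defines a section of $\pi$. Let $w_2$ be its value at $w_1$. Near $w_2$ the map $\pi$ is smooth and the Satake kernel is constant. Choose relative coordinates $z_1,\dots,z_m$ cutting out the section. Since $Y\to\Bun_G$ is smooth, \'etale locally we can lift $E''$ to a map $y'':Y_2\to Y$ that agrees with $y$ on the section. Then
\[
u(y)=u(y'')+\sum z_jv_j
\]
for some functions $v_j$. We claim that the $v_j$ vanish at $w_2$, and that $(y'',x',z,v)$ is \'etale there.

Source and target have the same dimension, so it suffices to show that $v$ restricts to coordinates centered at $w_2$ on the Schubert cell $\{z=0,\ y=w,\ x'=x\}$. Let $\mathcal L$ and $\mathcal L'$ be the lattices in $\fg((t))$ given by $E_w$ and $E'$. On the cell, $-v$ is the functional $\operatorname{Res}(\theta,-)$ on $\mathcal L'/(\mathcal L\cap\mathcal L')$. It vanishes at $w_2$ because $\fg_0[[t]]\subset\mathcal L'$. Its derivative there is the pairing
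\[
\mathcal L/(\mathcal L\cap\mathcal L')\times\mathcal L'/(\mathcal L\cap\mathcal L')\ni(a,b)\longmapsto\operatorname{Res}([\theta,a],b).
\]
The residue pairing between these two spaces is perfect, since both lattices are self-dual. Moreover $\ad\,\theta$ is invertible on the first space, which involves only the $\fg_j$ with $j\ne0$. This proves the claim.

So near $w_2$, the scheme $Z_2$ is \'etale over $Q^\circ\times X$, where
\[
Q^\circ=\{u+\textstyle\sum z_jv_j=0\}\subset Y\times\bA^{2m},
\]
and $\cK$ is pulled back from $Y$ up to shift. The map $Q^\circ\to Y$ is smooth away from $z=v=0$. Hence the support of $\Theta(\cK|_{Z_2})$ meets the fiber $\pi^{-1}(w_1)$, near $w_2$, at most in $w_2$. By proper base change, its stalk at $w_2$ is a direct summand of \eqref{step1}. Thus $\Theta(\cF_R|_{Q^\circ})$ vanishes at $(w,0,0)$.

\emph{Step 3.} Let $Q=\{uz_0^2+\sum z_jv_j=0\}\subset Y\times\bP^{2m}$. It is proper over $Y$, and smooth over $Y$ away from the vertices of the fibers over $Z$. So $\Theta$ of the pushforward of $\cF_R|_Q$ to $Y$ vanishes at $w$.

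The locus $z\neq0$ in $Q$ is an affine space bundle over $Y\times(\bP^m\setminus\mathrm{pt})$. Its complement is the disjoint union of $Y\times\bP^{m-1}$ and $Z\times\bA^m$. So the pushforward is built from shifts of $\cF_R$ and one copy of $\cF_R|_Z\langle-2m\rangle$. Therefore $\Theta(\cF_R|_Z)_w=0$.
\end{proof}

\begin{theorem}\label{cc}
We have $\CC(\cF)=[\Lambda]$.
\end{theorem}

\begin{proof}
Let $Y$ be a smooth affine chart over $R$. A characteristic cycle is determined by the Milnor formula at isolated characteristic points \cite{Sai}. So take a function on $Y_k$ with an isolated characteristic point $y$ for $\Lambda$, and lift it to a function $u$ on $Y$. After shrinking $Y$, the locus $\Sigma=\{du\in\Lambda_R\}$ is quasi-finite over $R$.

We use the continuity theorem of Deligne, Laumon and Saito \cite[Proposition 2.16]{Sai}. It applies to a sheaf with finite coefficients that is locally acyclic over the base, and locally acyclic for $u$ outside $\Sigma$. It says that the total dimension of the vanishing cycles at $y$ is the sum of the total dimensions at the points of $\Sigma_K$ specializing to $y$.

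To pass to finite coefficients, note that $\cF_R$ is ULA over $\bA^1_R$ on $Y\setminus\Sigma$, by Proposition \ref{ula}. Since $\bA^1_R$ is normal, it has an integral model there with the same property \cite[\S6]{HS}. Extend the generic fiber of this model to an integral model on $Y_K$, and take its ULA extension over $R$. By uniqueness of ULA extensions, this agrees with the original model outside $\Sigma$. Its reduction modulo $\ell$ descends, with both acyclicity properties, to a discrete valuation ring \cite[Proposition 1.8]{HS}. Reduction does not change total dimensions.

By the Milnor formula over $K$, the continuity theorem now says that $(\CC(\cF),du)_y$ is the sum of the numbers $([\Lambda_K],du)_{y'}$ over the points $y'$ specializing to $y$. Since $\Lambda_R$ is flat with Cohen--Macaulay fibers, this sum is $([\Lambda],du)_y$.
\end{proof}

Let $\Bun_N^\omega$ be the stack of $B$-bundles with induced $T$-bundle $\rho^\vee(\omega)$. The simple roots give a map $\Bun_N^\omega\to H^1(\omega)^r=\bA^r$. Let $\psi$ be the pullback of an Artin--Schreier sheaf along the sum of the coordinates.

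\begin{prop}\label{props}
\begin{enumerate}
\item The sheaf $\cF$ is cuspidal. Its restriction $\cF^\gamma$ to each connected component of $\Bun_G$ is simple, and $\operatorname{Ext}^*(\cF^\gamma,\cF^\gamma)$ is the exterior algebra on a $2n$-dimensional $\operatorname{Ext}^1$.
\item The Whittaker coefficient $R\Gamma_c(\Bun_N^\omega,\cF\otimes\psi)$ is one-dimensional.
\item The sheaf $\cF$ has a Weil structure that is compatible with the eigenproperty and pure of weight zero.
\end{enumerate}
\end{prop}

\begin{proof}
The main theorem of \cite{GR} identifies nilpotent sheaves on $\Bun_G$ with ind-coherent sheaves of nilpotent singular support on a union of components of the stack of restricted local systems. The equivalence respects Hecke functors and Eisenstein series, and takes the Whittaker coefficient to global sections. Specialization from $K$ corresponds to restriction to this union.

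Since $\cF\neq0$, the component of $\sigma$ belongs to the union. On it, specialization is a $t$-exact equivalence, and $\cF$ corresponds to the skyscraper at $\sigma$. The component is a formal polydisc with tangent space $H^1(X_k,\ad\,\sigma)$, of dimension $2n$, modulo the trivial action of the center of $G^\vee$. This gives (1). It also shows that every perverse $\sigma$-eigensheaf is a sum of copies of $\cF$.

The Verdier dual of $\cF$ is therefore the corresponding sheaf for the Chevalley twist of $\sigma$. Its Whittaker coefficient in the sense of \cite{GR} is one-dimensional, and dualizing gives (2).

The Frobenius pullback of $\cF$ is again a $\sigma$-eigensheaf, so it is isomorphic to $\cF$ as an eigensheaf. Each $\cF^\gamma$ is a simple Weil sheaf, hence pure of some weight $w_\gamma$ \cite{La,Su}. Hecke functors preserve purity and permute the components transitively. So the local system associated with $\sigma$ by an irreducible representation is pure of the corresponding weight $w_\gamma-w_{\gamma'}$. Its determinant is trivial, so $w_\gamma=w_{\gamma'}$. A twist makes all the weights zero.
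\end{proof}

We define $f_\sigma$ to be the trace function of this Weil sheaf.

\subsection{Betti numbers}\label{betti}
Suppose some simple root has slope greater than $2g-2$ on the Harder--Narasimhan reduction of $E$. The unipotent radical of the corresponding maximal parabolic then has no $H^1$. So the stalk $\cF_E$ is a shift of a stalk of the constant term, and it vanishes. Hence the support of $\cF$ is quasi-compact, and on it the slopes of $\fg_E$ are at most $(h-1)(2g-2)$. In particular $h^0(\fg_E)$ and $h^1(\fg_E)$ are at most $Cg$ there.

\begin{prop}\label{bettibound}
For every $E$, we have $\sum_j\dim H^j(\cF_E)\le C^g$.
\end{prop}

\begin{proof}
We may assume $E$ is in the support. Long root vectors span $\fg$, and a nonzero Higgs field vanishes at only finitely many points. So by Serre duality we can choose distinct points $x_1,\dots,x_m$ and long root vectors $e_j\in\fg_{E,x_j}$ such that the cocycles $e_j/t_j$ form a basis of $H^1(\fg_E)$. Regluing $E$ at each $x_j$ by $\exp(a_je_j/t_j)$ gives a map $\bA^m\to\Bun_G$ which is smooth at $0$.

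A Higgs field on the reglued bundle is an element $\theta$ of
\[
H=H^0\big(\fg_E\otimes\omega(2\textstyle\sum x_j)\big)
\]
such that each $\operatorname{Ad}(\exp(a_je_j/t_j))\theta$ is regular at $x_j$. These are equations of degree at most $3$ in $(a,\theta)$. The Hitchin equations have degree at most $h$. The covector defined by $\theta$ has coordinates $\pm\operatorname{Res}(\theta,e_j/t_j)$, which are linear in $\theta$.

So near $0\in\bA^m$, the pullback of $\Lambda$ is the isomorphic image, under a linear map, of a subscheme of $\bA^m\times H$ defined by equations of degree at most $\max(3,h)$. Both $m$ and $\dim H$ are at most $Cg$. By B\'ezout's inequality and Theorem \ref{cc}, the characteristic cycle agrees over a neighborhood of $0$ with an effective cycle of degree at most $C^g$ in $\bA^{2m}$.

Now we apply Sawin's bound \cite[Theorem 1.4]{Saw} to the reduction of a torsion-free lattice. For a perverse sheaf on a smooth $m$-fold, it bounds the dimension of $H^{-i}$ of a stalk by the multiplicity of the $i$th polar cycle at the point. For $i<m$, this cycle is the projection to the base of $\bP(\CC)\cap\bP(\mathcal V)$, where $\mathcal V$ is a rank $i+1$ subbundle of the cotangent bundle whose fiber at the point is general. For $i=m$ one takes the multiplicity of the zero section.

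Take $\mathcal V$ constant. Linear sections and linear projections do not increase degree, and multiplicity is at most degree. So each of the $m+1$ Betti numbers is at most $C^g$.
\end{proof}

\subsection{Hyperbolic symmetry}\label{hyp}
Let $P_1,\dots,P_s$ be the maximal parabolics containing the Harder--Narasimhan parabolic $P$ of $E$. Call a Higgs field on $E$ \emph{nondegenerate} if it lies in none of the subspaces $H^0(\fp_{i,E}\otimes\omega)$. Let $\Lambda_E^{\nd}\subset\Lambda_E$ be the nondegenerate locus, and put
\[
\nu=\max_E\dim\Lambda_E^{\nd}.
\]
We now construct the data of \ref{attract}.

The fundamental coweights corresponding to the $P_i$ identify $A=\Gm^s$ with the center of $M$. Conjugation by $A$ on $P$ extends to an action of the monoid $\bA^s$ by endomorphisms. Pushing out the $P$-reduction of $E$ gives a family $E_t$, for $t\in\bA^s$, with $E_{(1,\dots,1)}=E$ and with $E_{(0,\dots,0)}$ induced from $M$. All the $E_t$ have the same $M$-bundle, so $P$ is the Harder--Narasimhan parabolic of each of them.

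As in \cite{NT}, we uniformize by adding level structure along a large divisor $D$. Over a given quasi-compact open substack, the moduli $\Bun_G(D)$ of bundles trivialized on $D$ is a smooth quasi-projective variety, and $A$ acts by changing the trivialization. A trivialization of the $P$-reduction of $E$ along $D$ lifts our family to an equivariant map $e:\bA^s\to\Bun_G(D)$.

By Sumihiro's theorem, the fixed point $y_0=e(0)$ has an invariant affine neighborhood $Y$, which we may take to have an equivariant \'etale map $\eta$ to $V=T_{y_0}Y$. Being open and invariant, $Y$ contains the image of $e$. Let $\cF_Y$ be the pullback of $\cF\langle d-n\rangle$, where $d=\dim Y$. It is perverse and equivariant.

The nonzero weights on $V=H^1(\fg_{E_{(0,\dots,0)}}(-D))$ are restrictions of roots, so each has coordinates of one sign. For the $i$th factor of $A$, the attracting and fixed loci parametrize bundles with level structure for $P_i$ and for its Levi quotient. So hyperbolic localization is a shifted pullback of the constant term \cite[\S4]{DG}, and it vanishes on $\cF_Y$. Thus Theorem \ref{general} applies.

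Under $d\eta$, the positive part of $V$ for the $i$th factor corresponds to $H^1(\fu_{i,E_t}(-D))\subset T_{e(t)}Y$. Indeed both consist of the vectors in $e^*TY$ that this factor contracts to the zero section. So a Higgs field on $E_t$ lies in $L_i$ exactly when it takes values in $\fp_i$, and therefore
\begin{equation}\label{ndsupport}
\ssupp(\cF_Y)_{e(t)}\setminus L\subset\Lambda^{\nd}_{E_t}.
\end{equation}

\begin{prop}\label{degrees}
For every $E$, the stalk $\cF_E$ lies in degrees at most $\min(\dim\Lambda_E,\nu)-n$.
\end{prop}

\begin{proof}
The bound $\dim\Lambda_E-n$ is Theorem \ref{general} for the trivial torus, with $S$ a point.

For the other bound, let $\delta$ be the largest degree occurring in any stalk of $\cF$. It exists because the support is quasi-compact. Choose $E$ with $H^\delta(\cF_E)\neq0$, and let $\cK$ be the pullback of $\cF$ to $\bA^s$ along the family $E_t$. By Theorem \ref{general} and \eqref{ndsupport}, the complex $R\Gamma_c(\bA^s,\cK)[s-n]$ lies in degrees at most $s+\nu$.

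On the other hand, $\cK$ is constant on $\Gm^s$, so $H_c^{\delta+2s}(\Gm^s,\cK)\ne0$. The boundary $\bA^s\setminus\Gm^s$ contributes only in degrees at most $\delta+2s-2$. Hence $H_c^{\delta+2s}(\bA^s,\cK)\ne0$, and so $\delta\le\nu-n$.
\end{proof}

\subsection{Counting nilpotent Higgs fields}\label{count}
The number of positive roots of height $j$ is the number of exponents $m_i\ge j$. Therefore
\begin{equation}\label{kappa}
\sum_{\alpha>0}(2\hgt\alpha-1)=\kappa .
\end{equation}

\begin{prop}\label{nu}
We have $\nu\le(g-1)\kappa+2|\Phi^+|$.
\end{prop}

\begin{proof}
Let $\theta\in\Lambda_E^{\nd}$. There is a Borel reduction $B'$ of $E$ such that $\theta$ takes values in $\fn'\otimes\omega$, where $\fn'\subset\fg_E$ is its nilradical \cite[Appendix D]{AGKRRV}. Choose one for which $\deg\fn'$ is maximal. Let $\mathcal L_\alpha$, for $\alpha>0$, be the line bundles forming the graded pieces of $\fn'$. Define a coweight $y$ by
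\[
\deg\mathcal L_\alpha=-(2g-2)\,\alpha(y).
\]
We check the two hypotheses of Proposition \ref{ineq}.

If the component of $\theta$ in $\mathcal L_{\alpha_i}\otimes\omega$ is nonzero, then $\alpha_i(y)\le1$. If it is zero, then $\theta$ lies in the nilradical of the $i$th minimal parabolic, and we may replace $B'$ by any section of the associated ruled surface. By Nagata's theorem, some section has self-intersection at most $g$. Maximality gives $-\deg\mathcal L_{\alpha_i}\le g\le2g-2$. This proves (a).

Suppose (b) fails at $i$, and let $P'\supset B'$ be the $i$th maximal parabolic. Its nilradical $\fu'$ is then an extension of line bundles of positive degree, so $\fu'\subset\fu_E$. Taking orthogonals gives $\fp_E\subset\fp'$. So $P'$ is one of the maximal parabolics containing $P$. Since $\theta$ takes values in $\fp'$, this contradicts nondegeneracy.

By Proposition \ref{ineq}, only finitely many $y$ occur. For each of them, consider the scheme of pairs $(B',\theta)$ of degree $y$. Its dimension at a point is at most
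\[
h^0(\fg_E/\fb')+h^0(\fn'\otimes\omega)\le\sum_{\alpha>0}\big(h^0(\mathcal L_\alpha^{-1})+h^1(\mathcal L_\alpha^{-1})\big).
\]
Take a line bundle of degree $(2g-2)x$. If $x\in[0,1]$, then $h^0+h^1\le g+1$ by Clifford's theorem. Otherwise $h^0+h^1=(g-1)|2x-1|$. In both cases
\[
h^0+h^1\le2+(g-1)(1+2\dist(x)).
\]
Summing over $\alpha$, and applying Proposition \ref{ineq} and \eqref{kappa}, gives the bound.
\end{proof}

\begin{prop}\label{semistable}
If $E$ is semistable, then $\dim\Lambda_E\le(g+1)|\Phi^+|$.
\end{prop}

\begin{proof}
Fix a nilpotent orbit $\mathcal O$, and let $\widetilde{\mathcal O}=G\times_{Q}\fg_{\ge2}$ be the Jacobson--Morozov resolution of its closure \cite[\S8]{Ja}. A Higgs field that is generically in $\mathcal O$ lifts uniquely to a section of the twist of $\widetilde{\mathcal O}$ by $E$ and $\omega$. The tangent space to the scheme of such sections is $H^0(\mathcal T)$, where $\mathcal T$ is the pullback of the vertical tangent bundle. Its rank is $\dim\mathcal O\le2|\Phi^+|$.

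The action map $\fg_E\to\mathcal T$ is generically surjective, and $\fg_E$ is semistable of degree zero. So all slopes of $\mathcal T$ are nonnegative.

The one-form $(v,a^{-1}da)$ on $G\times\fg_{\ge2}$, in coordinates $(a,v)$, descends to $\widetilde{\mathcal O}$. Its differential extends the Kirillov form and has weight one under scaling. It gives an injection $\mathcal T\to\mathcal T^*\otimes\omega$. So all slopes of $\mathcal T$ are at most $2g-2$, and $\deg\mathcal T\le(g-1)\operatorname{rk}\mathcal T$.

Clifford's theorem for semistable bundles, applied to the Harder--Narasimhan pieces of $\mathcal T$, now gives
\[
h^0(\mathcal T)\le\tfrac12\deg\mathcal T+\operatorname{rk}\mathcal T\le(g+1)|\Phi^+|.\qedhere
\]
\end{proof}

\subsection{The stalk at the Kostant point}\label{kost}
The Harder--Narasimhan parabolic of $E_0=\rho^\vee(\omega)$ is $B$. Its automorphism group is $H=T\ltimes H^0(X,N_{E_0})$. By \eqref{kappa} and Riemann--Roch,
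\[
\nu_0:=\dim H=(g-1)\kappa+2r,\qquad |H(\Fq)|=(1-q^{-1})^rq^{\nu_0}.
\]

A Higgs field on $E_0$ has no components of height less than $-1$, and its components along the negative simple roots are constants. It is nondegenerate when all these constants are nonzero. The torus $T$ normalizes them to $1$ in a unique way. By Kostant's theorem on the regular slice, a nilpotent field normalized in this way is conjugate to the principal one by a unique section of $N_{E_0}$. So $\Lambda^{\nd}_{E_0}$ is a single free $H$-orbit. It is the orbit of the covector where the Kostant section meets $\Lambda$.

\begin{prop}\label{value}
We have $|f_\sigma(E_0)|=(1-q^{-1})^r\,q^{(\nu_0-n)/2}$.
\end{prop}

\begin{proof}
Choose $D$, $Y$ and $\eta$ over $\Fq$, and apply Theorem \ref{general} with $S$ a point. On $V^*\setminus L$, the perverse sheaf $\mu$ is supported on the orbit $\Lambda_{E_0}^{\nd}\simeq H$. The group $H$ acts on $\Bun_G(D)$ through its restriction to $D$, and fixes $y_0$. So by Proposition \ref{micro}(3), $\mu$ is geometrically constant on the orbit. Write it as $\mathsf M\langle\nu_0\rangle$, for a vector space $\mathsf M$ with a Frobenius action. This is the microstalk. We obtain
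\begin{equation}\label{stalk}
\cF_{E_0}\simeq R\Gamma_c(H,\Ql)\otimes\mathsf M\langle\nu_0+n\rangle .
\end{equation}

Next we show that $\dim\mathsf M=1$. The fibers of $\Bun_N^\omega\to\bA^r$ are classifying stacks of connected unipotent groups. So the $!$-pushforward $\cK$ of $\cF$ to $\bA^r$ has stalk at $0$ equal to a shift of $\cF_{E_0}$. By cuspidality, the Fourier transform of $\cK$ vanishes on the coordinate hyperplanes. By $T$-equivariance it is constant on their complement, with fiber the Whittaker coefficient. By Fourier inversion and Proposition \ref{props}(2), $\cF_{E_0}$ has total dimension $2^r$. Since $R\Gamma_c(H,\Ql)$ also has total dimension $2^r$, we get $\dim\mathsf M=1$.

Finally we compute the weight of $\mathsf M$. By \eqref{stalk}, the top cohomology of $\cF_{E_0}$ is $\mathsf M\langle n-\nu_0\rangle$. Since $\cF$ has weights $\le0$, so does $\mathsf M$. Vanishing cycles commutes with duality, so the same argument for the Verdier dual of $\cF$ shows that $\mathsf M^*$ has weight $\le0$. Hence $\mathsf M$ has weight zero. Taking traces in \eqref{stalk} gives
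\[
|f_\sigma(E_0)|=|H(\Fq)|\,q^{-(\nu_0+n)/2}.\qedhere
\]
\end{proof}

\subsection{The sup-norm}\label{sup}
It remains to compute the $L^2$-norm.

\begin{prop}\label{norm}
We have $C^{-g}\le q^{n/2}\|f_\sigma\|_2\le C^g$.
\end{prop}

\begin{proof}
Since $\cF$ is perverse and pure of weight zero, the trace function of its Verdier dual $\mathbb D\cF$ is $\overline{f_\sigma}$ \cite[Lemma 1.8.1]{Ka}. By the trace formula for stacks \cite{Su}, the contribution of a component $\gamma$ to $q^n\|f_\sigma\|_2^2$ is the trace of Frobenius on
\[
R\Gamma_c(\Bun_G,\cF^\gamma\otimes\mathbb D\cF^\gamma)\simeq R\mathrm{Hom}(\cF^\gamma,\cF^\gamma)^* .
\]
By Proposition \ref{props}(1) this trace is $\prod_{j=1}^{2n}(1-a_j^{-1})$, where the $a_j$ are the Frobenius eigenvalues on $\operatorname{Ext}^1$. By purity $|a_j|\ge q^{1/2}$. So each factor has absolute value between $1-2^{-1/2}$ and $2$. The contributions are nonnegative, and there are $|\pi_1(G)|$ of them.
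\end{proof}

Since $\cF$ is pure of weight zero, the Frobenius eigenvalues on $H^j(\cF_E)$ have absolute value at most $q^{j/2}$. Propositions \ref{bettibound}, \ref{degrees} and \ref{norm} therefore give
\[
|f_\sigma(E)|\le C^g\,q^{\min(\dim\Lambda_E,\,\nu)/2}\,\|f_\sigma\|_2
\]
for every $E\in\Bun_G(\Fq)$. Inserting Propositions \ref{nu} and \ref{semistable}, and comparing Proposition \ref{value} with Proposition \ref{norm}, we arrive at the main theorem.

\begin{theorem}\label{main}
Let $G$ be split, simple and adjoint, let $p>2h-2$, and let $X/\Fq$ have genus $g\ge2$. Suppose $\sigma$ is geometrically irreducible, with geometric centralizer the center of $G^\vee$. Put $\kappa=\sum m_i^2$. There is a constant $C$, depending only on $G$, such that
\[
C^{-g}\,q^{(g-1)\kappa/2+r}\le\frac{|f_\sigma(\rho^\vee(\omega))|}{\|f_\sigma\|_2}\le\frac{\|f_\sigma\|_\infty}{\|f_\sigma\|_2}\le C^g\,q^{(g-1)\kappa/2+|\Phi^+|}.
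\]
Moreover, $|f_\sigma(E)|\le C^gq^{(g+1)|\Phi^+|/2}\|f_\sigma\|_2$ if $E$ is semistable, and $|f_\sigma(E)|\le C^g\|f_\sigma\|_2$ if $E$ has no nonzero nilpotent Higgs field.
\end{theorem}

\end{document}
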